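\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Co}{Co}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Derivations, pro-$p$ trees and Stallings' theorem]{Derivations of pro-$p$ groups, pro-$p$ trees and Stallings' theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pro-$p$ version of the theorem of Dicks and Dunwoody on derivations. Given any pro-$p$ group $G$ and a continuous derivation $\delta$ of $G$ into a projective $\F_p[[G]]$-module, there is a pro-$p$ $G$-tree with finite edge stabilizers in which a subgroup fixes a vertex exactly when $\delta$ is inner on it. This contains Zalesskii's theorem that virtually free pro-$p$ groups act on pro-$p$ trees with finite vertex stabilizers. It also yields Stallings' theorem on ends for all pro-$p$ groups, finitely generated or not.
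\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Serre \cite{Se65} proved that a torsion free pro-$p$ group with an open free pro-$p$ subgroup is free. The same statement for abstract groups is due to Stallings \cite{St68} and Swan \cite{Sw}. Allowing torsion, Karrass, Pietrowski and Solitar \cite{KPS}, Cohen \cite{Coh} and Scott \cite{Sc} showed that virtually free groups act on trees with finite vertex stabilizers. These results rest on Stallings' theorem on ends \cite{St71}. They are all covered by a consequence of the Almost Stability Theorem of Dicks and Dunwoody \cite{DD}: the affine $G$-set defined by a derivation of $G$ into a projective module is the vertex set of a $G$-tree with finite edge stabilizers \cite[Theorem 5.4]{DD2}.

In the pro-$p$ category, Herfort and Zalesskii \cite{HZ} described the finitely generated virtually free groups, and Weigel and Zalesskii \cite{WZ} the finitely generated virtual free products. Zalesskii \cite{Z} then proved that every virtually free pro-$p$ group acts on a pro-$p$ tree with finite vertex stabilizers. In these three papers an open subgroup is assumed to split. Here we construct the tree from a derivation alone.

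\begin{thm}\label{main}
Let $G$ be a pro-$p$ group, $P$ a projective profinite $\F_p[[G]]$-module and $\delta:G\to P$ a continuous derivation. Then $G$ acts on a pro-$p$ tree with finite edge stabilizers, in such a way that a closed subgroup $H$ of $G$ fixes a vertex if and only if $\delta|_H$ is inner.
\end{thm}

There is no restriction on the size of $G$ or $P$, or on the torsion of $G$. A virtually free pro-$p$ group has such a derivation which is inner on no infinite subgroup (Remark \ref{vfree}), so the main theorem of \cite{Z} is a special case. In contrast with \cite{DD2}, we prescribe the subgroups that fix vertices and do not claim that the vertex set can be taken to be $P$.

When an open subgroup already acts on a tree, the edge stabilizers can be bounded by its index.

\begin{thm}\label{virtual}
Let $U$ be an open normal subgroup of a pro-$p$ group $G$, and let $U$ act on a pro-$p$ tree $S$ with trivial edge stabilizers. Then $G$ acts on a pro-$p$ tree $T$ such that $U$ acts freely on the edges of $T$, and a closed subgroup $H$ of $G$ fixes a vertex of $T$ if and only if $U\cap gHg^{-1}$ fixes a vertex of $S$ for every $g\in G$.
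\end{thm}

Taking $U$ free and $S$ its Cayley graph gives the theorem of \cite{Z} once more. Taking $U$ to be a free pro-$p$ product gives a version of \cite{WZ} without finite generation.

Korenev \cite{Ko} began the study of ends of pro-$p$ groups. In his theory $G$ has more than one end precisely when $H^1(G,\F_p[[G]])\neq0$. Whether Stallings' theorem holds in this setting is recorded as unknown in \cite{Z}. We prove it in the following form.

\begin{thm}\label{stallings}
For a pro-$p$ group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $H^1(G,\F_p[[G]])\neq 0$.
\item[(ii)] $G$ acts on a pro-$p$ tree without a global fixed vertex, and some open subgroup acts freely on the edges.
\item[(iii)] Some open subgroup of $G$ is $\Z_p$ or a free pro-$p$ product of two non-trivial groups.
\end{enumerate}
If $G$ is torsion free, they hold if and only if $G$ itself is $\Z_p$ or a free pro-$p$ product of two non-trivial groups. If $G$ is finitely generated, they hold if and only if $G$ splits non-trivially as an amalgamated free pro-$p$ product or a pro-$p$ HNN-extension over a finite subgroup.
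\end{thm}

Example \ref{examples} shows that finite generation cannot be dropped from the last sentence, and that in (ii) it is not enough to ask for finite edge stabilizers.

For finitely generated groups, the link between infinitely many ends and virtual free decompositions, and the torsion free case, are stated in Wingberg's preprint \cite[Theorem 2]{Win}. Combined with \cite{Ko} and \cite{WZ}, that statement gives the finitely generated case of Theorem \ref{stallings}. The argument there is based on Krull--Schmidt theory for finitely generated modules, and we make no use of it. To our knowledge Theorem \ref{main} is new even for finitely generated groups.

Chatzidakis and Zalesskii \cite{CZ} and Wilkes \cite{Wi2} proved the `if' part of the next statement. The converse was left open in \cite{CZ}.

\begin{cor}\label{access}
A finitely generated pro-$p$ group $G$ is accessible if and only if $H^1(G,\F_p[[G]])$ is a finitely generated $\F_p[[G]]$-module.
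\end{cor}

The idea of the proof is to lift a derivation to a non-abelian cocycle with values in a free pro-$p$ group $F$ whose basis is permuted by $G$. Such a cocycle makes $G$ act on the Cayley graph of $F$. We build the lift through central extensions of order $p$. The obstructions are invariant $2$-cocycles on the affine space of the derivation, and they vanish because the permutation module of that space is well approximated by permutation modules on virtually free $G$-spaces. This gives one tree for each open normal subgroup, and a lexicographic product combines these trees.

Two ideas are taken from \cite{HZ,Z}: the use of free pro-$p$ groups with a permuted basis, and the passage to a larger group in which the relevant finite subgroups form finitely many conjugacy classes. Our larger group is a wreath product instead of an HNN-extension. Coinduction of spaces goes back to Serre \cite{Se71}. The proofs of Theorems \ref{main} and \ref{virtual} use neither the results of \cite{HZ,Z} nor Weiss' theorem on $p$-adic permutation lattices, on which \cite{Z} depends.

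\medskip
{\bf Notation}
\medskip

Groups are pro-$p$, spaces are profinite, subgroups and submodules are closed, and maps are continuous. We put $\Lambda_G=\F_p[[G]]$. Modules are profinite left $\Lambda_G$-modules unless stated otherwise. For a $G$-space $X$ we write $G_x$ for the stabilizer of $x$, and $X^K$ for the set of fixed points of a subgroup $K$. The discrete module of continuous functions $X\to\F_p$ is denoted by $C(X)$.

\section{Preliminaries}

\subsection{Permutation modules}

The module $\F_p[[X]]$ is dual to $C(X)$, and we write $\langle f,\mu\rangle$ for the pairing. The augmentation is $\eps(\mu)=\langle 1,\mu\rangle$, and $\Delta(X)$ is its kernel. We identify $\F_p[[X\times X']]$ with $\F_p[[X]]\hot\F_p[[X']]$. The following facts are standard; see \cite[Chapter 5]{RZ} and \cite[Chapter V]{NSW}.

\begin{prop}\label{facts} Let $G$ be a pro-$p$ group.
\begin{enumerate}
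\item[(i)] A free $G$-space $X$ is isomorphic to $G\times X/G$. In particular it admits a $G$-map to every non-empty $G$-space.
\item[(ii)] A projective $\Lambda_G$-module is a product of copies of $\Lambda_G$, and so has the form $\F_p[[X]]$ for a free $G$-space $X$. It is projective over every subgroup, and its completed tensor product with any module is projective.
\item[(iii)] If $G$ acts on a pointed space $(X,*)$ freely outside $*$, then $\F_p[[X,*]]$ is projective.
\end{enumerate}
\end{prop}

For (iii), note that the dual module is a direct limit of coinduced modules, so its first cohomology vanishes.

\begin{lem}\label{orbit}
Let a pro-$p$ group $K$ act on $X$, and let $f\in C(X)$ and $\mu\in\F_p[[X]]$ be $K$-invariant. If $f$ vanishes on $X^K$, then $\langle f,\mu\rangle=0$. In particular, if $\eps(\mu)\ne0$ then $X^K\neq\emptyset$.
\end{lem}

\begin{proof}
We may replace $X$ by the clopen invariant set where $f\neq0$, so that $X^K=\emptyset$. By compactness $f$ factors through a finite quotient $K$-set without fixed points. There $f$ and the image of $\mu$ are constant on orbits, and all orbits have size divisible by $p$.
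\end{proof}

A \emph{derivation} $\delta:G\to P$ into a module $P$ is a map with $\delta(gh)=\delta(g)+g\delta(h)$. We denote by $V_\delta$ the space $P$ with the affine action $g\cdot x=gx+\delta(g)$. Thus $\delta|_H$ is inner if and only if $H$ fixes a point of $V_\delta$.

\subsection{Pro-$p$ trees}

A profinite graph is a space $T$ with a closed subset $V(T)$ of vertices and two retractions $d_0,d_1:T\to V(T)$. The set of edges $E(T)=T\setminus V(T)$ need not be closed. A non-empty profinite graph is a \emph{pro-$p$ tree} if
$$d_1-d_0:\F_p[[T/V(T),*]]\longrightarrow\Delta(V(T))$$
is an isomorphism. We use the following facts from \cite{RZ2} and \cite[Chapters 2 and 4]{R}.

An inverse limit of pro-$p$ trees is a pro-$p$ tree. If $K$ acts on a pro-$p$ tree $T$, then $T^K$ is empty or a pro-$p$ tree, and it is non-empty when $K$ is finite. In particular, a subgroup that fixes two distinct vertices fixes an edge.

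Let $F=F(Y,*)$ be the free pro-$p$ group on a pointed space. Its Cayley graph $F\times Y$ has vertex set $F\times\{*\}$, which we identify with $F$, and $d_0(f,y)=f$, $d_1(f,y)=fy$. It is a pro-$p$ tree. If $G$ acts on $(Y,*)$, then $F\rtimes G$ is a pro-$p$ group, and it acts on the Cayley graph by
\begin{equation}\label{cayley}
(a,g)(f,y)=(a\,{}^g\!f,\,gy).
\end{equation}

\subsection{Coinduced spaces}\label{coind}

Let $U$ be an open normal subgroup of $G$ and put $Q=G/U$. For a $U$-space $W$, let $W_q$ be the fibre of $G\times_UW\to Q$ over $q$, so that $W_1=W$. The \emph{coinduced} $G$-space is
$$\Co(W)=\prod_{q\in Q}W_q,\qquad (gv)_{gq}=gv_q .$$
Composition with the projection to $W_1$ is a bijection between the $G$-maps $X\to\Co(W)$ and the $U$-maps $X\to W$. This has two consequences.

\begin{lem}\label{adjoint} Let $W$ be a non-empty $U$-space.
\begin{enumerate}
\item[(i)] Every $G$-space on which $U$ acts freely admits a $G$-map to $\Co(W)$.
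\item[(ii)] A subgroup $H$ of $G$ fixes a point of $\Co(W)$ if and only if $U\cap gHg^{-1}$ fixes a point of $W$ for every $g\in G$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) use Proposition \ref{facts}(i). For (ii) take $X=G/H$, which is a finite union of $U$-orbits.
\end{proof}

Let $\tG$ be the group of those homeomorphisms of $G$ that commute with right multiplication by $U$ and induce a left translation on $Q$. It is the wreath product $U^Q\rtimes Q$, a pro-$p$ group, and it contains $G$ as the group of left translations. It acts on $G\times_UW$, and hence on $\Co(W)$, naturally in $W$.

\begin{lem}\label{conjugate}
Subgroups $K,K'$ of $G$ with $K\cap U=K'\cap U=1$ and $KU=K'U$ are conjugate in $\tG$.
\end{lem}

\begin{proof}
Let $k\mapsto k'$ be the isomorphism $K\to K'$ with $kU=k'U$. Choose a union $D$ of cosets of $U$ such that $G$ is the disjoint union of the sets $kD=k'D$, $k\in K$. The map $\phi(kx)=k'x$, where $x\in D$, belongs to $\tG$, and $\phi k\phi^{-1}=k'$.
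\end{proof}

\section{Approximate splittings}

For a non-empty $G$-space $V$ let $\partial:\F_p[[V^2]]\to\Delta(V)$ be the homomorphism with $\partial(v,w)=w-v$.

\begin{defi}
A \emph{splitting} for a $G$-map $\pi:V\to V'$ is a $G$-homomorphism $s:\Delta(V)\to\F_p[[V^2]]$ such that $\pi_*\partial s=\pi_*$ on $\Delta(V)$. We call $V$ \emph{approximately split} if every $G$-map from $V$ to a finite $G$-set has a splitting.
\end{defi}

A splitting for $\pi$ is also a splitting for every map that factors through $\pi$. All our splittings come from the next lemma.

\begin{lem}\label{tensor}
Let $U$ be an open normal subgroup of $G$ and $\rho:W\to\overline W$ a map of non-empty $U$-spaces. Suppose that $\Delta(W)$ has a submodule $B\subseteq\ker\rho_*$ such that $\Delta(W)/B$ is a projective $\Lambda_U$-module. Then the induced map $\pi:\Co(W)\to\Co(\overline W)$ has a splitting.
\end{lem}

\begin{proof}
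Put $V=\Co(W)$, $R=\F_p[[W]]/B$ and $M=\Delta(W)/B$. Write $M=\F_p[[X]]$ with $X$ a free $U$-space, and lift $X\to M$ to a $U$-map $\lambda:X\to\Delta(W)$. Applying $G\times_U-$ gives, for each $q\in Q$, objects $R_q$, $M_q$, $X_q$ and maps $\lambda_q:X_q\to\Delta(W_q)$. The $G$-module $\mathbf R=\widehat\bigotimes_qR_q$ is a quotient of $\F_p[[V]]=\widehat\bigotimes_q\F_p[[W_q]]$, and $\pi_*$ factors through it. Filter it by the submodules
$$\mathbf R^{(n)}=\sum_{S\subseteq Q,\ |S|=n}\Big(\widehat\bigotimes_{q\in S}M_q\Big)\hot\Big(\widehat\bigotimes_{q\notin S}R_q\Big).$$
Then $\mathbf R^{(1)}$ is the image of $\Delta(V)$ and $\mathbf R^{(|Q|+1)}=0$. Since $R_q/M_q=\F_p$, applying the augmentation to the factors outside $S$ gives
\begin{equation}\label{graded}
\mathbf R^{(n)}/\mathbf R^{(n+1)}=\bigoplus_{|S|=n}\widehat\bigotimes_{q\in S}M_q=\bigoplus_{|S|=n}\F_p\Big[\Big[\prod_{q\in S}X_q\Big]\Big].
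\end{equation}

Let $Y$ be the disjoint union of the spaces $\prod_{q\in S}X_q$ over all non-empty $S\subseteq Q$. It is a $G$-space on which $U$ acts freely, so Lemma \ref{adjoint}(i) gives a $G$-map $\beta:Y\to V$. For $y\in\prod_{q\in S}X_q$ put
$$m(y)=\bigotimes_{q\in S}\lambda_q(y_q)\otimes\bigotimes_{q\notin S}\beta(y)_q\in\Delta(V).$$
This defines a $G$-homomorphism $m:\F_p[[Y]]\to\Delta(V)$. If $|S|=n$, the image of $m(y)$ in $\mathbf R$ lies in $\mathbf R^{(n)}$, and its class in \eqref{graded} is $y$. Hence $m$ induces an isomorphism $\F_p[[Y]]\to\mathbf R^{(1)}$.

Let $a:\Delta(V)\to\F_p[[Y]]$ be the projection to $\mathbf R^{(1)}$ followed by the inverse of this isomorphism. Then $\pi_*ma=\pi_*$. Define the $G$-homomorphism $t:\F_p[[Y]]\to\F_p[[V^2]]$ by $t(y)=\beta(y)\otimes m(y)$. As $\eps(m(y))=0$, we have $\partial t=m$. So $s=ta$ is a splitting for $\pi$.
\end{proof}

Now let $\delta:G\to\Lambda_G$ be a derivation and $U$ an open normal subgroup. We write $V_{\delta,U}$ for the affine space of the composite of $\delta$ with $\Lambda_G\to\F_p[G/U]$. Then $V_\delta=\varprojlim_UV_{\delta,U}$.

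In the decomposition $\Lambda_G=\bigoplus_{q\in Q}\F_p[[q]]$ by cosets, let $\delta_1:U\to\Lambda_U$ be the component of $\delta|_U$ at the trivial coset. Let $W$ be the affine $U$-space of $\delta_1$, let $\overline W=\F_p$ be that of $\eps\delta_1$, and let $\rho:W\to\overline W$ be the augmentation. The projection $V_\delta\to W$ is a $U$-map. The $q$-th coordinate of the corresponding $G$-map $V_\delta\to\Co(W)$ is the projection to $\F_p[[q]]$ followed by a homeomorphism onto $W_q$. The same applies to $V_{\delta,U}$, so we may identify
\begin{equation}\label{affine}
V_\delta=\Co(W),\qquad V_{\delta,U}=\Co(\overline W),
\end{equation}
with $\rho$ inducing the natural projection.

\begin{prop}\label{affine split}
For every derivation $\delta:G\to\Lambda_G$ the space $V_\delta$ is approximately split.
\end{prop}

\begin{proof}
Every map from $V_\delta$ to a finite set factors through some $V_{\delta,U}$. So it suffices to check the hypothesis of Lemma \ref{tensor} for the map $\rho$ above.

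Let $P$ be the additive group of $\Lambda_U$ and $J$ the augmentation ideal of its completed group algebra $\F_p[[P]]$. Under the identification $\F_p[[W]]=\F_p[[P]]$ we have $\Delta(W)=J$. An element $u\in U$ acts by the algebra automorphism induced by its linear action on $P$, followed by multiplication by the group element $\delta_1(u)$, which lies in $1+J$. Hence the closed powers $J^n$ are submodules, and the action on $J^n/J^{n+1}$ is the one induced by the linear action on $P$.

For $1\le n<p$ the module $J^n/J^{n+1}$ is the $n$-th completed symmetric power of $P$. Indeed, the group algebra of a finite quotient of $P$ has the form $\F_p[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$, and we may pass to the limit. Since $n!$ is invertible, this symmetric power is a direct summand of $P^{\hot n}$, and so it is projective. Therefore $J/J^p$ is projective. Finally $\rho_*(J^p)=0$, because the augmentation ideal of the group algebra of a group of order $p$ has $p$-th power zero. Take $B=J^p$.
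\end{proof}

The next proposition will remove the obstructions to lifting.

\begin{prop}\label{obstruction}
Let $V$ be an approximately split $G$-space, and let $\omega:V^3\to\F_p$ be a $G$-invariant map such that
\begin{equation}\label{cocycle}
\omega(v,w,x)-\omega(u,w,x)+\omega(u,v,x)-\omega(u,v,w)=0
\end{equation}
for all $u,v,w,x\in V$. Then there is a $G$-invariant map $c:V^2\to\F_p$ with
$$c(u,v)+c(v,w)-c(u,w)=\omega(u,v,w),$$
such that $c$ vanishes on $(V^K)^2$ for every subgroup $K$ for which $\omega$ vanishes on $(V^K)^3$.
\end{prop}

\begin{proof}
Choose a $G$-map $\pi:V\to V_0$ to a finite $G$-set such that $\omega$ factors through $V_0^3$, and let $s$ be a splitting for $\pi$. For $x\in V$ put $\omega_x(v,w)=\omega(x,v,w)$. By \eqref{cocycle},
$$\langle\omega_x-\omega_{x'},\mu\rangle=\langle\omega(x,x',\cdot),\partial\mu\rangle\qquad(\mu\in\F_p[[V^2]]),$$
and the right side is zero if $\pi_*\partial\mu=0$. Therefore
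$$c(v,w)=\big\langle\omega_x,\,(v,w)-s(w-v)\big\rangle$$
does not depend on $x$. It follows that $c$ is $G$-invariant. Since $s$ is additive, \eqref{cocycle} gives
$$c(u,v)+c(v,w)-c(u,w)=\omega_x(u,v)+\omega_x(v,w)-\omega_x(u,w)=\omega(u,v,w).$$

Suppose that $\omega$ vanishes on $(V^K)^3$, and let $v,w\in V^K$. Take $x=v$. The function $\omega_v$ is $K$-invariant and vanishes on $(V^2)^K$, and the element $(v,w)-s(w-v)$ is $K$-invariant. By Lemma \ref{orbit}, $c(v,w)=0$.
\end{proof}

\section{Lifting to free pro-$p$ groups}

Throughout this section $U$ is an open normal subgroup of $G$, and $\tG$ is the wreath product of Subsection \ref{coind}. A map $\gamma$ from $V^2$ to a group is \emph{multiplicative} if $\gamma(u,v)\gamma(v,w)=\gamma(u,w)$ for all $u,v,w\in V$.

\begin{prop}\label{lifting}
Let $(Y,*)$ be a pointed $\tG$-space on which $U$ acts freely outside $*$, and let $N_0$ be a $\tG$-invariant normal subgroup of $F=F(Y,*)$. Let $V$ be an approximately split $G$-space and $\eta:V^2\to Y$ a $G$-map which is multiplicative modulo $N_0$. Then there is a multiplicative $G$-map $\gamma:V^2\to F$ with $\gamma\equiv\eta$ modulo $N_0$.
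\end{prop}

\begin{proof}
For $K\le G$ let $F_K$ be the subgroup of $F$ generated by $Y^K$. It is fixed pointwise by $K$, it decreases when $K$ increases, and it is trivial if $K\cap U\neq1$.

Consider the pairs $(N,\gamma)$ in which $N\le N_0$ is a $\tG$-invariant normal subgroup of $F$, and $\gamma:V^2\to F/N$ is a multiplicative $G$-map that agrees with $\eta$ modulo $N_0$ and satisfies
\begin{equation}\label{constraint}
\gamma\big((V^K)^2\big)\subseteq F_KN/N\qquad\text{for all }K\le G.
\end{equation}
The map $\eta$ gives such a pair with $N=N_0$. Say that $(N',\gamma')$ is greater than $(N,\gamma)$ if $N'\le N$ and $\gamma'$ lifts $\gamma$. The inverse limit of a chain is an upper bound for it, because $\bigcap_iF_KN_i=F_K\bigcap_iN_i$ by compactness. So there is a maximal pair $(N,\gamma)$, and we must show that $N=1$.

Suppose that $N\ne1$. As $F\rtimes\tG$ is a pro-$p$ group, it has a normal subgroup $N'$ of index $p$ in $N$. The group $Z=N/N'\cong\F_p$ is central in $F'=F/N'$ and is fixed pointwise by $\tG$. Let $F'_K$ be the image of $F_K$ in $F'$. Call a subgroup $K$ of $G$ \emph{rigid} if $F'_K\cap Z=1$. If $K$ is rigid, $F'_K$ maps injectively to $F/N$; otherwise $F'_K$ contains $Z$. Put
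$$\Omega=\{(x,f)\in V^2\times F'\mid f\text{ is a lift of }\gamma(x)\}.$$
This is a $G$-space with a commuting free action of $Z$, and $\Omega/Z=V^2$. By \eqref{constraint}, for each $x\in V^2$ there is a lift $f_x\in F'_{G_x}$ of $\gamma(x)$. Let $C$ be the set of those $(x,f)\in\Omega$ for which either $f=1$, or $f\in F'_K$ for some rigid $K\le G_x$. It is $G$-invariant.

\smallskip
\emph{Step 1. The projection $C\to V^2$ is injective.}
If $K\le G_x$ is rigid, then $f_x\in F'_K$, so $f_x$ is the only lift of $\gamma(x)$ in $F'_K$. Also $1\in F'_K$. Hence if $G_x$ has a rigid subgroup, the only point of $C$ over $x$ is $(x,f_x)$. If it has none, the only possible point is $(x,1)$.

\smallskip
\emph{Step 2. The set $C$ is closed.}
The points with $f=1$ form a closed set, and a subgroup $K$ with $K\cap U\neq1$ contributes no other points. By Lemma \ref{conjugate} there are finitely many rigid subgroups $K_1,\dots,K_r$ such that every rigid $K$ with $K\cap U=1$ is conjugate in $\tG$ to one of them. If $\phi\in\tG$ and $K=\phi K_j\phi^{-1}\le G$, then $F'_K={}^\phi F'_{K_j}$, so $K$ is rigid. Thus $C$ is the union of the points with $f=1$ and the intersections of $\Omega$ with the sets
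$$\{(x,{}^\phi\! f)\mid x\in V^2,\ \phi\in\tG,\ f\in F'_{K_j},\ \phi K_j\phi^{-1}\le G_x\},\qquad j=1,\dots,r.$$
Each of these is the image of a closed subset of the compact space $V^2\times\tG\times F'_{K_j}$.

\smallskip
\emph{Step 3. There is a $G$-map $\sigma:V^2\to F'$ lifting $\gamma$ such that $\sigma((V^K)^2)\subseteq F'_K$ for all rigid $K$.}
The group $G_x$ fixes $f_x$ and $Z$, so it fixes every point of $\Omega$ over $x$. Hence $Z$ acts freely on $\Omega/G$, and Proposition \ref{facts}(i) gives a $G$-invariant $Z$-map $\Omega\to Z$. This identifies $\Omega$ with $V^2\times Z$, where $G$ acts trivially on the second factor. By Steps 1 and 2, $C$ is the graph of a continuous invariant function from a closed invariant subset of $V^2$ to $Z$. Since $V^2/G$ is profinite, this function extends to a continuous invariant function on $V^2$. We obtain a $G$-map $\sigma$ lifting $\gamma$ whose graph contains $C$. If $K$ is rigid and $x\in(V^K)^2$, then $(x,f_x)\in C$, so $\sigma(x)=f_x\in F'_K$.

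\smallskip
\emph{Step 4. The lift can be made multiplicative.}
Put
$$\omega(u,v,w)=\sigma(u,v)\sigma(v,w)\sigma(u,w)^{-1}\in Z.$$
This map is $G$-invariant. Computing $\sigma(u,v)\sigma(v,w)\sigma(w,x)$ in two ways shows that it satisfies \eqref{cocycle}. If $K$ is rigid, the values of $\omega$ on $(V^K)^3$ lie in $F'_K\cap Z=1$. Let $c:V^2\to Z$ be given by Proposition \ref{obstruction}. Then $\gamma'=\sigma c^{-1}$ is a multiplicative $G$-map lifting $\gamma$. For rigid $K$ it agrees with $\sigma$ on $(V^K)^2$, so it maps this set into $F'_K$. For the other $K$ the same inclusion follows from \eqref{constraint} and $Z\le F'_K$. Thus $(N',\gamma')$ is greater than $(N,\gamma)$, a contradiction.
\end{proof}

We now turn the lift into an action.

\begin{thm}\label{tree}
Let $\rho:W\to\overline W$ be a map of non-empty $U$-spaces such that no non-trivial element of $U$ fixes two points of $W$ with different images. Suppose that $V=\Co(W)$ is approximately split. Then $G$ acts on a pro-$p$ tree $T$ with the following properties.
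\begin{enumerate}
\item[(i)] $U$ acts freely on $E(T)$, and $E(T)$ is compact if $\overline W$ is finite.
\item[(ii)] There is a $G$-map $V\to V(T)$.
\item[(iii)] Every vertex stabilizer fixes a point of $\overline V=\Co(\overline W)$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $v\mapsto\bar v$ for the $\tG$-map $V\to\overline V$ induced by $\rho$. Let $(Y,*)$ be obtained from $V^2$ by collapsing the closed set $\{(v,w)\mid\bar v=\bar w\}$ to a point, and let $\eta:V^2\to Y$ be the quotient map. The group $\tG$ acts on $(Y,*)$. If $\bar v\ne\bar w$, then $v_q$ and $w_q$ have different images for some $q\in Q$. So the hypothesis on $\rho$ shows that $U$ acts freely outside $*$.

Put $F=F(Y,*)$. The rule $(v,w)\mapsto\bar w-\bar v$ defines a $\tG$-equivariant homomorphism $\theta:F\to\F_p[[\overline V]]$, and $\eta$ is multiplicative modulo $\ker\theta$. Proposition \ref{lifting} gives a multiplicative $G$-map $\gamma:V^2\to F$ with $\theta\gamma(v,w)=\bar w-\bar v$.

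Fix $v_0\in V$. For $g\in G$ and $v\in V$ we have
\begin{equation}\label{twist}
\gamma(v_0,gv_0)\,{}^g\gamma(v_0,v)=\gamma(v_0,gv_0)\gamma(gv_0,gv)=\gamma(v_0,gv).
\end{equation}
Taking $v=hv_0$ shows that $g\mapsto(\gamma(v_0,gv_0),g)$ is a homomorphism $G\to F\rtimes G$. Through it and \eqref{cayley}, $G$ acts on the Cayley graph $T=F\times Y$.

The stabilizer of an edge $(f,y)$ fixes $y\ne*$, and $*$ is isolated in $Y$ if $\overline W$ is finite. This proves (i). By \eqref{twist} the map $v\mapsto\gamma(v_0,v)$ is a $G$-map $V\to V(T)$, which proves (ii). Finally,
$$\bar v_0+\theta\big(\gamma(v_0,gv_0)\,{}^g\!f\big)=g\big(\bar v_0+\theta(f)\big).$$
So the stabilizer of the vertex $f$ fixes the element $\bar v_0+\theta(f)$ of $\F_p[[\overline V]]$, which has augmentation $1$. Now (iii) follows from Lemma \ref{orbit}.
\end{proof}

\section{Actions with finite edge stabilizers}

We begin with the case where an open subgroup acts on a tree.

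\begin{proof}[Proof of Theorem \ref{virtual}]
Put $W=V(S)$. The module $\Delta(W)\cong\F_p[[S/V(S),*]]$ is projective over $\Lambda_U$ by Proposition \ref{facts}(iii). By Lemma \ref{tensor} with $B=0$, the identity map of $V=\Co(W)$ has a splitting, so $V$ is approximately split. A non-trivial element of $U$ fixes no edge of $S$, and hence at most one vertex. So Theorem \ref{tree} applies with $\rho$ the identity. In the resulting tree a subgroup fixes a vertex if and only if it fixes a point of $V$. Lemma \ref{adjoint}(ii) completes the proof.
\end{proof}

For a derivation we first construct one tree for each open normal subgroup.

\begin{prop}\label{level}
Let $\delta:G\to\Lambda_G$ be a derivation and $U$ an open normal subgroup of $G$. Then $G$ acts on a pro-$p$ tree $S(\delta,U)$ such that the set of edges is compact, $U$ acts freely on it, there is a $G$-map from $V_\delta$ to the set of vertices, and every vertex stabilizer fixes a point of $V_{\delta,U}$.
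\end{prop}

\begin{proof}
Take $\rho:W\to\overline W=\F_p$ as in \eqref{affine}. Suppose that $1\ne u\in U$ fixes $w,w'\in W$. Then $w'-w\in\F_p[[U]]$ is invariant under left multiplication by $u$, which has no fixed point in $U$. By Lemma \ref{orbit} we get $\eps(w'-w)=0$, that is, $\rho(w)=\rho(w')$. Now apply Proposition \ref{affine split} and Theorem \ref{tree}.
\end{proof}

These trees are combined by the next lemma. For two trees it is a form of the standard refinement of one tree by another (compare \cite[Section 4]{Z2}).

\begin{lem}\label{product}
Let $(S_i)_{i\in I}$ be pro-$p$ $G$-trees with compact sets of edges, indexed by a totally ordered set. Suppose that for all $i<j$ there is a $G$-map $b_{ij}:E(S_i)\to V(S_j)$. Then there is a pro-$p$ $G$-tree $T$ with $V(T)=\prod_iV(S_i)$, such that every edge stabilizer of $T$ fixes an edge of some $S_i$.
\end{lem}

\begin{proof}
For $J\subseteq I$ put
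$$T_J=\Big\{x\in\prod_{i\in J}S_i\ \Big|\ x_j=b_{ij}(x_i)\text{ whenever }i<j\text{ and }x_i\in E(S_i)\Big\}.$$
This set is $G$-invariant, and it is closed because each $E(S_i)$ is open in $S_i$. With coordinatewise incidence maps it is a profinite graph with vertex set $\prod_{i\in J}V(S_i)$. Each of its edges has exactly one coordinate which is an edge. Put $T=T_I$. The assertion on stabilizers is clear, and $T$ is the inverse limit of the $T_J$ with $J$ finite. It remains to show by induction on $|J|$ that these are pro-$p$ trees.

The graph $T_\emptyset$ is a point. Let $j$ be the largest element of $J$ and $J'=J\setminus\{j\}$. Then $E(T_J)$ is the disjoint union of two compact sets: $V(T_{J'})\times E(S_j)$, and a set that projects homeomorphically onto $E(T_{J'})$. So the projection $T_J\to T_{J'}$ induces an epimorphism of the complexes $\F_p[[E]]\to\F_p[[V]]$ of the two graphs. Its kernel is the completed tensor product of $\F_p[[V(T_{J'})]]$ with the acyclic complex $\F_p[[E(S_j)]]\to\Delta(V(S_j))$. Hence $T_J$ is a pro-$p$ tree if $T_{J'}$ is.
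\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Write $P$ as a product of copies of $\Lambda_G$, and let $\delta_a:G\to\Lambda_G$ be the components of $\delta$. Consider the trees $S(\delta_a,U)$ for all $a$ and all open normal subgroups $U$, and order the pairs $(a,U)$ totally.

Let $(a,U)$ and $(a',U')$ be two pairs. The edges of $S(\delta_a,U)$ form a profinite $G$-space on which $U$ acts freely. By \eqref{affine}, the space $V_{\delta_{a'}}$ is coinduced from $U$. So Lemma \ref{adjoint}(i) gives a $G$-map from these edges to $V_{\delta_{a'}}$, and hence to the vertices of $S(\delta_{a'},U')$. Thus Lemma \ref{product} applies. It gives a pro-$p$ $G$-tree with finite edge stabilizers in which $H$ fixes a vertex if and only if $H$ fixes a vertex of every $S(\delta_a,U)$.

If $\delta|_H$ is inner, then $H$ fixes a point of every $V_{\delta_a}$, and so a vertex of every $S(\delta_a,U)$. Conversely, if $H$ fixes a vertex of every $S(\delta_a,U)$, then all the finite sets $(V_{\delta_a,U})^H$ are non-empty. Their inverse limit over $U$ is $(V_{\delta_a})^H$, which is therefore non-empty for every $a$. Hence $\delta|_H$ is inner.
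\end{proof}

Applying the theorem to the product of all derivations $G\to\Lambda_G$ gives the following.

\begin{cor}\label{universal}
Every pro-$p$ group $G$ acts on a pro-$p$ tree with finite edge stabilizers in which a subgroup $H$ fixes a vertex if and only if the restriction $H^1(G,\Lambda_G)\to H^1(H,\Lambda_G)$ is zero. In particular, if this restriction is non-zero for every infinite $H$, then $G$ acts on a pro-$p$ tree with finite vertex stabilizers.
\end{cor}

\begin{rem}\label{vfree}
Suppose that $G$ has an open normal free subgroup $U$. The set $W=\{\mu\in\Lambda_U\mid\eps(\mu)=1\}$ is an affine $U$-space over the projective module $\Delta(U)$, and by Lemma \ref{orbit} the action of $U$ on it is free. The space $\Co(W)$ is affine over the module coinduced from $\Delta(U)$, which is projective because $U$ is open. An infinite subgroup of $G$ meets $U$ non-trivially, so it fixes no point of $\Co(W)$. For the corresponding derivation, Theorem \ref{main} therefore gives an action with finite vertex stabilizers.
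\end{rem}

\section{Ends and splittings}

For second countable trees the next proposition follows from the pro-$p$ Kurosh theorem \cite[Theorem 9.6.1]{R}. That theorem fails in general (see \cite{HaZ}), but a decomposition into two factors survives.

\begin{prop}\label{free product}
Let $G$ act on a pro-$p$ tree with trivial edge stabilizers and without a global fixed vertex. Then $G$ is $\Z_p$ or a free pro-$p$ product of two non-trivial groups.
\end{prop}

\begin{proof}
We omit the coefficients $\F_p$ from cohomology. For a $G$-space $X$ write $H^n_G(X)=H^n(G,C(X))$, so that $H^n_G(G/A)=H^n(A)$. Let $W$ be the set of vertices. The module $C(W)/\F_p$ is dual to the projective module $\Delta(W)$. Hence $H^1(G)\to H^1_G(W)$ is surjective and $H^2(G)\to H^2_G(W)$ is injective.

Let $W=W_1\cup\dots\cup W_n$ be a partition into non-empty clopen invariant subsets. By Zorn's lemma there are subgroups $A_i$ and $G$-maps $\phi_i:W_i\to G/A_i$ such that $\phi_i$ does not lift to $G/A$ for any proper subgroup $A$ of $A_i$. Then $\phi_i^*:H^1(A_i)\to H^1_G(W_i)$ is injective. Indeed, a non-zero $\chi\in H^1(A_i)$ is the class of the equivariant $\F_p$-covering $G/\ker\chi\to G/A_i$, and $\phi_i^*\chi=0$ would mean that $\phi_i$ lifts to this covering.

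The map $H^k(G)\to H^k_G(W)$ factors through $\bigoplus_iH^k(A_i)$. It follows that the restriction $H^k(G)\to\bigoplus_iH^k(A_i)$ is surjective for $k=1$ and injective for $k=2$. So we can choose a free pro-$p$ group $L$ and a homomorphism $L\to G$ such that
$$A_1\amalg\dots\amalg A_n\amalg L\longrightarrow G$$
induces an isomorphism on $H^1$ and an injection on $H^2$. Such a homomorphism of pro-$p$ groups is an isomorphism \cite[(1.6.15)]{NSW}.

Suppose that the proposition is false for $G$. Then for every partition $L=1$, and at most one $A_i$ is non-trivial. For $n=1$ this gives $A_1=G$, so $H^1(G)\to H^1_G(W)$ is injective. For $n=2$ it shows that $G$ acts freely on one of the two parts. Any two orbits are separated by such a partition, so there is an orbit $Gw$ outside which the action is free. By Proposition \ref{facts}(iii), applied to $W$ with $Gw$ collapsed to a point, the map $H^1_G(W)\to H^1_G(Gw)=H^1(G_w)$ is injective. Thus the restriction $H^1(G)\to H^1(G_w)$ is injective, and $G_w=G$. This is a contradiction.
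\end{proof}

For finitely generated groups we use \cite[Theorem 4.2]{CZ}: \emph{a finitely generated pro-$p$ group acting on a pro-$p$ tree without a global fixed vertex splits non-trivially as an amalgamated free pro-$p$ product or a pro-$p$ HNN-extension over an edge stabilizer.} As in \cite{CZ}, all splittings are proper, that is, the vertex groups embed.

\begin{proof}[Proof of Theorem \ref{stallings}]
(i)$\Rightarrow$(ii). Let $\delta:G\to\Lambda_G$ be a derivation which is not inner. Then $G$ has no fixed point in $V_\delta$, and so by compactness it has none in some $V_{\delta,U}$. The tree $S(\delta,U)$ of Proposition \ref{level} is as required.

(ii)$\Rightarrow$(iii). Let $T$ be the tree and $U$ an open normal subgroup acting freely on its edges. If $U$ fixed a vertex, then the finite group $G/U$ would fix a vertex of the pro-$p$ tree $T^U$. So $U$ fixes no vertex, and Proposition \ref{free product} applies to it.

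(iii)$\Rightarrow$(i). Let $U$ be such an open subgroup. It acts with trivial edge stabilizers and without a fixed vertex on a pro-$p$ tree, namely its Cayley graph or the standard tree of the free product. Let $W$ be the set of vertices and $w\in W$. By Lemma \ref{orbit} the derivation $u\mapsto uw-w$ into $\Delta(W)$ is not inner. Since $\Delta(W)$ is a product of copies of $\Lambda_U$, we get $H^1(U,\Lambda_U)\ne0$. By Shapiro's lemma this group is isomorphic to $H^1(G,\Lambda_G)$.

The edge stabilizers in (ii) are finite. If $G$ is torsion free they are trivial, and Proposition \ref{free product} applies to $G$ itself; the converse is contained in (iii). If $G$ is finitely generated, (ii) gives a splitting over a finite subgroup by the theorem quoted above. Conversely, suppose that $G$ splits non-trivially over a finite subgroup $K$. Then $G$ fixes no vertex of the standard tree, and any open normal subgroup meeting $K$ trivially acts freely on its edges.
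\end{proof}

Following \cite{Wi1}, $G$ is \emph{accessible} if there is a bound on the number of edges of a reduced proper finite graph of pro-$p$ groups with finite edge groups and fundamental group $G$. Here \emph{reduced} means that no edge is fictitious, and an edge is \emph{fictitious} if it is not a loop and its group is equal to the group of one of its ends. Collapsing a fictitious edge changes neither the fundamental group nor the first Betti number of the graph.

\begin{proof}[Proof of Corollary \ref{access}]
The `if' part is proved in \cite{CZ,Wi2}. Suppose that $G$ is accessible with bound $n$. To a reduced decomposition attach the list of the orders of its edge groups, written in increasing order and completed to length $n$ by the symbol $\infty$. Among the reduced decompositions whose graph has the largest first Betti number, choose one whose list is lexicographically least. Its vertex groups $G_v$ are finitely generated, because $G$ is and the edge groups are finite.

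We claim that $H^1(G_v,\Lambda_{G_v})=0$ for all $v$. If not, some $G_v$ splits non-trivially over a finite subgroup $K$, by Theorem \ref{stallings}. The incident edge groups are finite, so they are conjugate into vertex groups of this splitting. We may therefore refine the decomposition by a new edge with group $K$, and then reduce it.

In the HNN case the Betti number increases, which is impossible. In the case $G_v=A\amalg_KB$ the new edge is not fictitious. Any fictitious edge of the refinement has group $A$ or $B$, of order greater than $|K|$. Collapses only enlarge vertex groups, so they create no further fictitious edges. Thus the list gains the entry $|K|$ and loses only larger entries. It becomes lexicographically smaller while the Betti number is unchanged, which is again impossible.

By the claim and Proposition \ref{facts}(ii), $H^1(G_v,\Lambda_G)=0$ for all $v$. The Mayer--Vietoris sequence now gives an epimorphism of right $\Lambda_G$-modules
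$$\bigoplus_e(\Lambda_G)^{G_e}\longrightarrow H^1(G,\Lambda_G).$$
The sum is finite, and $(\Lambda_G)^{G_e}$ is generated by the sum of the elements of $G_e$.
\end{proof}

We close with the two examples announced in the introduction.

\begin{example}\label{examples}
Let $A$ be the product of countably infinitely many groups of order $p$. Let $X$ be a Cantor set, and let $(K_x)_{x\in X}$ be finite subgroups of $A$ such that $\{(x,k)\mid k\in K_x\}$ is closed in $X\times A$. The quotient $Y=\bigcup_x\{x\}\times A/K_x$ of $X\times A$ is compact, Hausdorff and totally disconnected, so it is a profinite $A$-space. Put $G=F(Y)\rtimes A$. By \eqref{cayley}, $G$ acts on the Cayley graph of $F(Y)$. No vertex is fixed, and the edge stabilizers are the conjugates of the $K_x$.

Let $S$ be any pro-$p$ $G$-tree, and let $X'$ be the set of those $x$ for which some element of $K_x$ fixes no edge of $S$. We claim that if $X'$ is dense in $X$, then $G$ fixes a vertex of $S$. An element of $A$ that fixes no edge fixes exactly one vertex, and its centralizer fixes that vertex too. As $A$ is abelian, this vertex $v$ is the same for all such elements and is fixed by $A$. For $x\in X'$ the fibre of $Y$ over $x$ centralizes $K_x$, so it fixes $v$. These fibres are dense in $Y$, and the claim follows.

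\smallskip
(a) Let $A_0$ be an open subgroup of index $p$ in $A$, and take $X=A\setminus A_0$ and $K_x=\langle x\rangle$. The open subgroup $F(Y)\rtimes A_0$ acts freely on the edges of the Cayley graph, so $H^1(G,\Lambda_G)\neq0$. Suppose that $S$ is the standard tree of a splitting of $G$ over a finite subgroup $K$. An element of $A$ that fixes an edge of $S$ lies in the image of $K$ under $G\to A$. So $X'$ is cofinite and $G$ fixes a vertex. Thus $G$ has more than one end, but no non-trivial splitting over a finite subgroup.

\smallskip
(b) Let $x_1,x_2,\dots$ be a dense sequence of distinct points of $X$. Take $K_{x_n}$ to be the $n$-th factor of $A$, and $K_x=1$ for all other $x$. If an open subgroup acts freely on the edges of $S$, it contains almost all the $K_{x_n}$. So $X'$ is dense and $G$ fixes a vertex. By Theorem \ref{stallings} we have $H^1(G,\Lambda_G)=0$, although $G$ acts on a pro-$p$ tree with finite edge stabilizers and without a global fixed vertex.
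\end{example}

\end{document}
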